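\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Om}{\Omega}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\sech}{sech}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
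\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*}

\title{Global exact controllability for Schr\"odinger equations under the
geometric control condition, up to the sharp logarithmic growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider semilinear Schr\"odinger equations on smooth bounded domains and
compact manifolds of any dimension, with an additive control supported in a
region that satisfies the geometric control condition. For every globally
Lipschitz nonlinearity, we prove global exact controllability in $L^2$ in every
positive time. We also determine how much logarithmic growth is admissible. If
$f:\CC\to\CC$ is merely continuous and
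\[
 |f(z)|\le C(1+|z|)\log^2(2+|z|)
\]
with an arbitrary constant $C$, then any two states of positive Sobolev
regularity can be joined in any time. The exponent $2$ cannot be increased. All
$L^2$ states are allowed in one dimension and, for
$f(z)=\lambda z\log|z|^2$, in every dimension. This answers two questions of
Zuazua with no convexity assumption on the geometry. The proof uses Besicovitch
sets to reduce the control problem to a differential inclusion described by
subharmonic functions.
\end{abstract}

\section{Introduction}

The purpose of this paper is to determine which growth of the nonlinearity
preserves the exact controllability of the Schr\"odinger equation, for large
data and in arbitrary time, under the geometric hypothesis of the linear theory.
Let $\Om\subset\R^n$, $n\ge1$, be a smooth bounded connected domain and let
$\omega\subset\Om$ be open and nonempty. With $Q=(0,T)\times\Om$ and
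$Q_\omega=(0,T)\times\omega$, we study
\begin{equation}\label{eq:main}
 \begin{cases}
 i\partial_ty=\Delta y+f(y)+\one_\omega h&\text{in }Q,\\
 y=0&\text{on }(0,T)\times\partial\Om,\\
 y(0)=y_0&\text{in }\Om .
 \end{cases}
\end{equation}
For $f=0$, the geometric control condition (GCC) gives exact controllability in
every positive time, by the work of Lebeau \cite{Lebeau}. Zuazua
\cite[Section~3]{Zuazua} asked whether the controllability of the linear
equation persists for large data in two situations (see also
\cite{LaurentSurvey,ZhangLi}):
\begin{enumerate}
\item[\textbf{(a)}] $f$ is globally Lipschitz, with an arbitrary constant;
\item[\textbf{(b)}] $f$ is superlinear by a power of a logarithm, as is
$f(z)=\lambda z\log|z|^2$.
\end{enumerate}

Zhang and Li \cite{ZhangLi} recently answered \textbf{(a)} when the uncontrolled
region carries a suitable strictly convex function. They answered \textbf{(b)}
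in one dimension, for Lipschitz perturbations of real radial nonlinearities that
grow at most like a small multiple of $|z|\log^{3/2}|z|$. The convexity and the
exponent $3/2$ both come from treating $f$ as a perturbation in a Carleman
estimate.

We answer both questions under GCC alone, in every dimension, and we find the
exact threshold in \textbf{(b)}. Every continuous nonlinearity of growth
$O(|z|\log^2|z|)$ gives a controllable equation (Theorem~\ref{thm:main}), and
this is false for each larger power of the logarithm
(Theorem~\ref{thm:sharp}). The proof does not absorb the nonlinearity. It uses
it as a second control, which acts in the whole domain.

\subsection{Comparison with existing works}

The closest work is \cite{ZhangLi}. Its phase condition implies GCC, and is
strictly stronger (Example~\ref{ex:geometry}). Its logarithmic class on an
interval consists of the maps $z\phi(|z|)+\mathfrak g(z)$ with $\phi$ real,
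$\mathfrak g$ Lipschitz and $r|\phi'(r)|\le D(1+|\log r|)^\gamma$, where either
$\gamma<1/2$, or $\gamma=1/2$ and the leading coefficient is small. Large
coefficients at $\gamma=1/2$ are left open there. Theorem~\ref{thm:main} covers
every $\gamma\le1$ and every $D$, and $\phi$ may be complex. On the other hand,
\cite{ZhangLi} bounds the cost of the control, whereas our argument gives no
such bound.

For polynomial nonlinearities, small data are controlled in arbitrary time by
perturbation; see Rosier and Zhang \cite{RosierZhang}. Large data are treated by
Dehman, G\'erard and Lebeau \cite{DGL}, Laurent \cite{Laurent1d} and Loyola
\cite{Loyola}. These works first stabilize the equation, so they use a
conserved quantity and a time that depends on the data. Global results in small
time are known for bilinear controls acting on the whole space; see Nersesyan
\cite{Nersesyan} and the references there.

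For the heat equation, Fern\'andez-Cara and Zuazua \cite{FCZ} proved
controllability below the exponent $3/2$ and gave counterexamples above the
exponent $2$. The short proof of Theorem~\ref{thm:sharp} is their test function
argument, adapted to \eqref{eq:main}.

Several other ingredients have classical origins. Wave packets on a Besicovitch
set go back to Fefferman \cite{Fefferman}, and our planar configuration is a
variant of the one in Keich \cite{Keich}. Iterated circle means and their
relation to subharmonic functions appear in the theory of analytic martingales
\cite{Edgar,BuSch}; they play the role of the laminates of Kohn and Strang
\cite{KohnStrang}. Fast switching in time is the usual device of relaxed control
theory. The large auxiliary trajectory of Section~\ref{sec:trajectory} is in the
spirit of Coron's return method \cite{Coron}, and its spatial weight is that of
Fursikov and Imanuvilov \cite{FI}.

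\subsection{Main results}

We begin with the hypotheses on $f$ and on $\omega$.

\begin{assumption}\label{ass:f}
The map $f:\CC\to\CC$ is continuous and, for some finite $C_f$,
\begin{equation}\label{eq:log2}
 |f(z)|\le C_f(1+|z|)\log^2(2+|z|)\qquad(z\in\CC).
\end{equation}
\end{assumption}

\begin{assumption}[GCC]\label{ass:gcc}
There is $T_0>0$ such that no generalized geodesic of length $T_0$ is contained
in the compact set $K_\omega=\overline{\Om\setminus\omega}$.
\end{assumption}

Generalized geodesics are the rays of geometric optics, as in \cite{BLR}. Let
$A$ be the Dirichlet realization of $-\Delta$ on $H=L^2(\Om;\CC)$, and put
$U(t)=e^{itA}$ and $P=i\partial_t+A$.

\begin{definition}\label{def:join}
We say that $y_0$ \emph{can be joined to $y_1$ in time $T$} if there are
$h\in L^2(Q_\omega)$ and $y\in C([0,T];H)$ such that $f(y)\in L^2(Q)$,
$y(T)=y_1$ and
\[
 y(t)=U(t)y_0-i\int_0^tU(t-t')\bigl(f(y(t'))+\one_\omega h(t')\bigr)\dd t'
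 \qquad(0\le t\le T).
\]
\end{definition}

For superlinear $f$, the requirement $f(y)\in L^2(Q)$ calls for a little
integrability of the endpoints. For $r\ge2$ set
\[
 \cX_r=\{v\in H:\ U(\cdot)v\in L^r((-1,1)\times\Om)\}.
\]
Clearly $\cX_2=H$. By the Sobolev embedding, each space $H^\eps(\Om)$, $\eps>0$,
is contained in some $\cX_r$ with $r>2$. If $n=1$, then $\cX_4=H$ by the
periodic $L^4$ estimate; see \cite[Lemma~4.2]{ZhangLi}.

\begin{theorem}\label{thm:main}
Suppose that Assumptions~\ref{ass:f} and~\ref{ass:gcc} hold. Then $y_0$ can be
joined to $y_1$ in every time $T>0$ in each of the following cases:
\begin{enumerate}
\item $f$ is globally Lipschitz, or more generally $|f(z)|\le C(1+|z|)$, and
$y_0,y_1\in H$;
\item $y_0,y_1\in\cX_r$ for some $r>2$. This includes all
$y_0,y_1\in H^\eps(\Om)$, $\eps>0$, and all $y_0,y_1\in H$ when $n=1$.
\end{enumerate}
\end{theorem}

\begin{remark}
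A continuous $f$ need not give a well-posed Cauchy problem, so
Definition~\ref{def:join} asks for the existence of a controlled solution. The
solution is determined by $y_0$ and $h$ whenever
\begin{equation}\label{eq:one-sided}
 \bigl|\Imag\bigl((f(z)-f(w))\overline{(z-w)}\bigr)\bigr|\le C|z-w|^2,
\end{equation}
by Gronwall's inequality. This holds for Lipschitz maps, for
$\lambda z\log|z|^2$ with $\lambda\in\R$ (with $C=2|\lambda|$), and for their
sums. If $n=1$, our solution lies in $L^4(Q)$, which is the uniqueness class
used in \cite{ZhangLi}.
\end{remark}

The exponent in \eqref{eq:log2} is optimal, in every dimension.

\begin{theorem}\label{thm:sharp}
Let $f(z)=|z|\log^\alpha(2+|z|)$ with $\alpha>2$, and suppose that
$\Om\setminus\overline\omega\ne\varnothing$. For every $T>0$ there is
$y_0\in C_c^\infty(\Om)$ that cannot be joined to any state in time $T$, and
cannot be joined to $0$ in any time.
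\end{theorem}

For the logarithmic Schr\"odinger equation, no condition on the endpoints is
needed in any dimension. Its $L^2$ solutions are defined by continuous extension
of the $H^1_0$ flow \cite{CH,CHO}; we recall this in
Section~\ref{subsec:lognls}.

\begin{theorem}\label{thm:lognls}
Let $f(z)=\lambda z\log|z|^2$ with $\lambda\in\R$, and suppose that
Assumption~\ref{ass:gcc} holds. For all $T>0$ and $y_0,y_1\in H$, there is
$h\in L^2(Q_\omega)$ such that the $L^2$ solution of \eqref{eq:main} satisfies
$y(T)=y_1$.
\end{theorem}

\subsection{Extension to Riemannian manifolds}

\begin{proposition}\label{prop:manifold}
Theorems~\ref{thm:main}, \ref{thm:sharp} and~\ref{thm:lognls} remain true when
$\Om$ is the interior of a smooth compact connected Riemannian manifold, with or
without boundary, and $\Delta$ is its Laplace--Beltrami operator.
\end{proposition}

All proofs below are written in this generality. If $\partial\Om=\varnothing$,
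then $H^1_0=H^1$ and the statements about the boundary are void.

\begin{example}\label{ex:geometry}
(i) The condition of \cite{ZhangLi} provides a function $\psi$ with
$D^2\psi\ge c>0$ near $K_\omega$ and $\partial_\nu\psi=0$ on the adjacent
boundary. Along a generalized geodesic in $K_\omega$, the derivative of $\psi$
is continuous at reflections and increases at rate at least $c$. As it is
bounded, GCC follows.

(ii) On a flat two-dimensional torus, let $\omega$ be a finite union of open
discs with disjoint closures that meets every straight line. Then GCC holds. No
function is strictly convex near $K_\omega$, because every point of $K_\omega$,
including a maximum point, is the midpoint of a segment contained in $K_\omega$.

(iii) GCC cannot simply be omitted. On the round two-sphere, controllability
already fails for $f=0$ if $\overline\omega$ misses a great circle
\cite{LaurentSurvey}.
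\end{example}

\subsection{Main idea of the proof}

There are three steps.

\medskip
\emph{1. Controlled waves with prescribed modulus.}
Under GCC, the operator $P$ has a compact right inverse modulo controls. Sources
that are only weakly small can therefore be removed. We then consider the space
$\cK$ of linear controlled trajectories from $0$ to $0$. The intensity $|w|^2$
of a high-frequency element of $\cK$ is transported along rays, so it cannot be
localized. In $L^p$ with $p<2$ there is no such constraint: we show that
\emph{every nonnegative function is a limit of moduli $|w|$, with $w\in\cK$
weakly small}. We send many short pulses with different speeds along the same
rays. Their paths in space--time tile a prescribed region, and outside it they
pile up on a Besicovitch set.

\medskip
\emph{2. Subharmonic relaxation.}
Adding such a wave to a state $u$ replaces $f(u)$ by its mean over a circle
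centered at $u$, with a radius that can be chosen freely at each $(t,x)$. By
iteration, the equation $Pu=f(u)$ outside $\omega$ may be replaced by an
inclusion $Pu\in\cF(u)$, where the convex set $\cF(z)$ is defined by the
subharmonic minorants of the components of $f$. For $f(z)=|z|$, the inclusion
says that $Pu$ is real and $Pu\ge|u|$. Schauder's theorem turns a sufficiently
robust solution of the inclusion into an exact solution with the same endpoints.

\medskip
\emph{3. Solving the inclusion.}
Either $\cF$ has an affine selection, and the problem is linear, or all the sets
$\cF(z)$ are stable under translation along one half-line. In the second case we
have, after a rotation, an arbitrary nonnegative source at our disposal. For
real $\eta$, the function $u=(-i\partial_t-\Delta)\eta$ satisfies
$Pu=(\partial_t^2+\Delta^2)\eta$. If $\eta$ has the spatial profile $e^\Phi$,
this can be made positive and of size $|\nabla\Phi|^2e^\Phi$, while the
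nonlinearity has size $\Phi^2e^\Phi$. For $\Phi\approx se^{\mu\psi}$ and large
$\mu$, the first quantity dominates. This explains the exponent $2$, and why
$C_f$ may be large.

\subsection{Organization of the paper}

Section~\ref{sec:linear} contains the linear theory.
Sections~\ref{sec:waves}, \ref{sec:relaxation} and~\ref{sec:trajectory}
construct the waves, prove the relaxation principle and solve the inclusion. The
theorems are deduced in Section~\ref{sec:proofs}. An elliptic estimate is
verified in Appendix~\ref{app:elliptic}.

\section{A compact linear control operator}\label{sec:linear}

\subsection{Notation and geometric facts}

Assumption~\ref{ass:gcc} is in force, except in the proof of
Theorem~\ref{thm:sharp}. We use it through two standard consequences. First, it
implies observability for the wave equation \cite{BLR}; no assumption on the
order of contact of rays with the boundary is needed \cite{BDLR}. This gives the
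resolvent estimate \cite{BZ,Miller}
\begin{equation}\label{eq:resolvent}
 \|v\|_H\le C(1+|\tau|)^{-1/2}\|(A-\tau)v\|_H+C\|v\|_{L^2(\omega)}
 \qquad(v\in D(A),\ \tau\in\R).
\end{equation}
Second, almost every billiard trajectory is defined for all times and has only
transversal reflections, finitely many in finite time \cite[Chapter~6]{CFS}.
Hence:
\begin{enumerate}
\item[(G)] Through almost every point of $\Om$ passes a ray that meets $\omega$
in both directions, at arclength at least $1$, after finitely many reflections,
all of them transversal.
\end{enumerate}

We write $\xi\cdot z=\Real(\bar\xi z)$ and $\|\cdot\|_a=\|\cdot\|_{L^a(Q)}$. The
notation $F\equiv G$ means that $F,G\in L^2(Q)$ and $F=G$ almost everywhere
outside $Q_\omega$. The operator $P$ acts on distributions in $t$ with values in
$D(A)'$, so a function $v\in C([0,T];H)$ with $Pv\in L^2(Q)$ satisfies Duhamel's
formula. Set
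\begin{align*}
 Y&=C([0,T];H)\cap L^2(0,T;H^1_0),\\
 Y_0&=\{v\in Y:\ Pv\in L^2(Q),\ v(0)=v(T)=0\},\qquad
 \cK=\{w\in Y_0:\ Pw\equiv0\}.
\end{align*}
The space $Y_0$ is a Hilbert space for the norm
$(\|v\|_{L^2H^1}^2+\|Pv\|_2^2)^{1/2}$. The Gagliardo--Nirenberg inequality gives
$Y\subset L^{p_*}(Q)$, where $p_*=2+4/n$. The conjugate exponent is
$q_*=2(n+2)/(n+4)$. Until Section~\ref{subsec:construction} we only use that $f$
is continuous and
\begin{equation}\label{eq:beta}
 |f(z)|\le C(1+|z|)^\beta,\qquad 1<\beta<1+\frac2{n+2}=\frac2{q_*}.
\end{equation}
We fix exponents $q$ and $p$ with
\[
 q_*<q<p=\beta q<2 .
\]

\subsection{A right inverse that gains one derivative}

\begin{lemma}\label{lem:causal}
There are bounded linear maps $R_\pm:L^2(Q)\to Y$ such that
$\|PR_\pm F\|_2\le C\|F\|_2$,
\[
 PR_\pm F\equiv F,\qquad (R_+F)(0)=0,\qquad (R_-F)(T)=0,
\]
and $R_+^*=R_-$ on $L^2(Q)$. Their norms are bounded uniformly for $T\le1$.
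\end{lemma}

\begin{proof}
For $\zeta=\gamma+i\tau$ with $\gamma\ge1$, let
$R(\zeta)=(A+i\zeta+i\zeta^{1/2}\one_\omega)^{-1}$. If $v=R(\zeta)F$, the
imaginary part of $\langle F,v\rangle$ gives
\[
 \gamma\|v\|_H^2+2^{-1/2}|\zeta|^{1/2}\|v\|_{L^2(\omega)}^2\le\|F\|_H\|v\|_H .
\]
The same coercivity shows that $R(\zeta)$ exists and is holomorphic. We claim
that $\|v\|_H\le C|\zeta|^{-1/2}\|F\|_H$. This is immediate if
$\gamma\ge|\tau|$. Otherwise we insert
\[
 \|(A-\tau)v\|_H\le2\|F\|_H+|\zeta|^{1/2}\|v\|_{L^2(\omega)}
\]
into \eqref{eq:resolvent}, and use the preceding bound for
$\|v\|_{L^2(\omega)}$ and Young's inequality. The real part of
$\langle F,v\rangle$ then gives $\|v\|_{H^1}\le C\|F\|_H$.

Extend $F\in L^2(Q)$ by zero, multiply its Laplace transform by $R(\zeta)$, and
invert. By the Paley--Wiener theorem we obtain a function $v$ that vanishes for
$t<0$ and solves $Pv=F+\one_\omega h$ on $\R$, with
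$\|e^{-t}v\|_{L^2H^1}+\|e^{-t}h\|_{L^2H}\le C\|F\|_2$. Let $R_+F=v|_Q$. The time
reversal $(JF)(t)=\overline{F(T-t)}$ commutes with $P$, and we put $R_-=JR_+J$.
Since $R_+$ is a convolution in time and $R(\zeta)$ equals its transpose,
$R_+^*=R_-$.
\end{proof}

From now on, $\chi\in C^\infty([0,T])$ is equal to $1$ near $0$ and to $0$ near
$T$. A \emph{potential} is a smooth map $M$ from $\overline\Om$ to the
real-linear maps of $\CC$. It does not depend on time.

\begin{proposition}\label{prop:inverse}
For every $T>0$ and every potential $M$, there is a bounded real-linear map
$\Lambda_M:L^2(Q)\to Y_0$ with $(P-M)\Lambda_MF\equiv F$. It extends to a
bounded map
\begin{equation}\label{eq:gain}
 \Lambda_M:L^a(Q)\to L^b(Q),\qquad q_*\le a\le2,\quad
 \frac1b=\frac1a-\frac1{n+2}.
\end{equation}
The maps $\Lambda_M$ and $R_\pm$ are compact from $L^q$ to $L^2$, and from $L^2$
to $L^b$ for $b<p_*$.
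\end{proposition}

\begin{proof}
The maps $R_\pm$ send $L^2$ to $L^{p_*}$, and by duality $L^{q_*}$ to $L^2$. By
interpolation they satisfy \eqref{eq:gain}. They are compact on $L^2$ by the
Aubin--Lions lemma, and so is the embedding of $Y_0$ in $L^2$. Put
\[
 R_0=\chi R_++(1-\chi)R_-,\qquad K=i\chi'(R_+-R_-)-MR_0 .
\]
Then $R_0$ maps $L^2$ to $Y_0$ and $(P-M)R_0F\equiv F+KF$. Thus the range of
\begin{equation}\label{eq:onto}
 Y_0\times L^2(Q_\omega)\to L^2(Q),\qquad (v,h)\mapsto(P-M)v-\one_\omega h,
\end{equation}
contains the range of $I+K$. Since $K$ is compact, it is closed and has finite
codimension. Its real orthogonal complement consists of the solutions
$\varphi\in C([0,T];H)$ of $P\varphi=M^*\varphi$ that vanish on $Q_\omega$.

Let $N_T$ be the space of initial values of these solutions. It is finite
dimensional for every $T$, and it decreases with $T$. Hence $N_{T_1}=N_{T_2}$
for some $0<T_1<T_2\le T$. This space is invariant under the flow for small
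positive times. So it lies in $D(A)$ and is invariant under the generator
$i(A-M^*)$. A basis $(\varphi_j)$ therefore satisfies
$|\Delta\varphi_j|\le C\sum_k|\varphi_k|$ and vanishes on $\omega$. By unique
continuation for such elliptic inequalities \cite{Aronszajn}, the space is
trivial, and so is $N_T$.

Consequently \eqref{eq:onto} is onto and has a bounded right inverse. Let
$R_1:L^2\to Y_0$ be its first component. Then $\Lambda_M=R_0-R_1K$ satisfies the
equation and \eqref{eq:gain}, and it is compact on $L^2$. Compactness from $L^2$
to $L^b$ follows by interpolation. Compactness from $L^q$ to $L^2$ follows by
splitting a source into a bounded part and a part that is small in $L^{q_*}$.
\end{proof}

We write $\Lambda$ for $\Lambda_M$ when $M=0$.

\subsection{Regularization of the endpoints}

\begin{lemma}\label{lem:regularize}
Assume \eqref{eq:beta}, where $\beta=1$ is also allowed. Let
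$y_0\in\cX_{2\beta}$ and $u_*\in H^1_0$. For every sufficiently small $T$, the
state $y_0$ can be joined in time $T$ to some state in $u_*+C_c^\infty(\Om)$, by
a solution that belongs to $\chi Uy_0+Y$.
\end{lemma}

\begin{proof}
Let $\mathcal V$ be the convex set of all $v\in\chi Uy_0+Y$ with $Pv\equiv0$,
$v(0)=y_0$ and $v(T)\in u_*+C_c^\infty(\Om)$. Every $v\in Uy_0+Y$ with
$Pv\equiv0$ and $v(0)=y_0$ lies in the closure of $\mathcal V$ in
$L^{2\beta}(Q)$. To see this, put
\[
 v_\eps=e^{-\eps A}v+U(t-T)x_\eps,\qquad d_\eps=(1-\chi)(v_\eps-v),
\]
where $x_\eps\in H^1_0$ has norm at most $\eps$ and is chosen so that
$v_\eps(T)\in u_*+C_c^\infty(\Om)$. Then $d_\eps\to0$ in $L^{2\beta}$ and
$Pd_\eps\to0$ in $L^2$, while $v+d_\eps-\Lambda Pd_\eps\in\mathcal V$.

Let $\mathbb B$ be the closed unit ball of $L^{2\beta}(Q)$. Since $2\beta<p_*$,
Lemma~\ref{lem:causal} and H\"older's inequality show that
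$\|Uy_0+R_+f(y)\|_{2\beta}\le1/2$ on $\mathbb B$ when $T$ is small. The
continuous map $\mathcal G(y)=Uy_0+(R_+-\Lambda)f(y)$ sends $\mathbb B$ into a
compact subset of $\overline{\mathcal V}$. A partition of unity gives a
continuous map $\widetilde{\mathcal G}$ from $\mathbb B$ to the convex hull of
finitely many points of $\mathcal V$, with
$\|\widetilde{\mathcal G}-\mathcal G\|_{2\beta}\le1/2$. By Schauder's theorem,
there is $y\in\mathbb B$ with $y=\widetilde{\mathcal G}(y)+\Lambda f(y)$. It has
the required properties.
\end{proof}

\section{Controlled waves with prescribed modulus}\label{sec:waves}

Fix a dense sequence $(\xi_j)_{j\ge1}$ in the unit ball of $L^{p'}(Q)$, and
define
\[
 d(w)=\sum_j2^{-j}\Bigl|\int_Qw\,\overline{\xi_j}\Bigr|+\dist_{L^p}(w,\cK).
\]
This is a seminorm on the complex space $L^p(Q)$, and $d(w)\le2\|w\|_p$. A
bounded sequence satisfies $d(w_j)\to0$ exactly when it tends weakly to zero and
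its distance to $\cK$ tends to zero.

\begin{proposition}\label{prop:modulus}
For every nonnegative $a\in L^p(Q)$,
\[
 \inf\{d(w):\ |w|=a\text{ almost everywhere}\}=0 .
\]
\end{proposition}

\subsection{A planar construction}

A \emph{strip} is a set $S=\{(\ell,\sigma)\in\R^2:\sigma-c_S\ell\in I_S\}$,
where $1\le c_S\le3$ and $I_S$ is a bounded open interval. A \emph{piece} of $S$
is a parallelogram $S^0=S\cap\{\ell\in J_S\}$, where $J_S$ is a bounded open
interval.

\begin{lemma}\label{lem:planar}
Let $D\subset(-L,L)\times\R$ be an open rectangle and let $\eps>0$. There are
finitely many strips $S$, with pairwise disjoint pieces $S^0\subset D$, such
that
\[
 \Bigl|D\setminus\bigcup_SS^0\Bigr|<\eps,\qquad
 \int_{|\ell|\le L}\Bigl(\sum_S\one_{S\setminus S^0}\Bigr)^{p/2}
 \dd\ell\dd\sigma<\eps .
\]
\end{lemma}

\begin{proof}
Fix $\eta\in(0,1)$, put $\ell_\eta=(1+\eta)/(1-\eta)$, and set
\[
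 g_u(\ell)=\bigl(1-(1-\eta^2)u\bigr)(1+\ell)+\eta(1-\ell)\qquad(0\le u\le1).
\]
For an integer $m$, consider the $2^m$ sets
\begin{equation}\label{eq:model}
 0<\sigma-\sum_{k=1}^m\epsilon_k2^{-k}g_{k/m}(\ell)<\eta^22^{-m},
 \qquad\epsilon\in\{0,1\}^m,
\end{equation}
and let $\mathfrak n_m$ be the sum of their indicator functions.

If $|\ell|\le1$, then $g_u(\ell)$ is nonincreasing in $u$ and lies in
$[2\eta^2,2]$. Two of the sums in \eqref{eq:model} whose digits first differ at
the index $k$ are therefore at distance at least
\[
 2^{-k}g_{k/m}-\sum_{j=k+1}^m2^{-j}g_{j/m}\ge2^{-m}g_{k/m}\ge2\eta^22^{-m}.
\]
So the parts of the sets \eqref{eq:model} over $|\ell|<1$ are disjoint. They lie
in $[-1,1]\times[0,2]$ and have total area $2\eta^2$.

If $|\ell|>\ell_\eta$, then $\eta(\ell-1)/(\ell+1)\in(\eta^2,1)$, and hence
$g_{u_0}(\ell)=0$ for some $u_0\in(0,1)$. With $k_0=\lfloor mu_0\rfloor$ we have
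$|g_{k/m}(\ell)|\le(1+|\ell|)(k-k_0)/m$ for $k>k_0$. Group the sets according to
their first $k_0$ digits. The support of $\mathfrak n_m(\ell,\cdot)$ then has
measure at most
\[
 2^{k_0}\Bigl(\sum_{k>k_0}2^{-k}\frac{(1+|\ell|)(k-k_0)}m+2^{-m}\Bigr)
 \le\frac{2(1+|\ell|)}m+2^{k_0-m},
\]
which tends to zero. Since $\int\mathfrak n_m\dd\sigma=\eta^2$ and $p<2$,
H\"older's inequality gives $\int\mathfrak n_m^{p/2}\dd\sigma\to0$. This integral
is at most $\eta^2$ for every $\ell$. By dominated convergence, for any $L'$ and
all large $m$,
\begin{equation}\label{eq:model-error}
 \int_{1\le|\ell|\le L'}\mathfrak n_m^{p/2}\le2(\ell_\eta-1)\cdot2\eta^2 .
\end{equation}

The slopes in \eqref{eq:model} lie in $[-1,1]$. The shear
$\sigma\mapsto\sigma+2\ell$ turns these sets into strips, and turns
$[-1,1]\times[0,2]$ into a fixed parallelogram $\Pi$. Given an open set
$D'\subset D$, cover half of its measure by finitely many disjoint homothetic
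copies of $\Pi$ contained in $D'$. Place in each copy the image of the above
configuration, choosing $L'$ and then $m$ large. The pieces fill at least the
fraction $\eta^2/4$ of $D'$. Start with $D'=D$, remove the closures of the
pieces, and repeat until the remaining measure is less than $\eps$. As
$t\mapsto t^{p/2}$ is subadditive, \eqref{eq:model-error} bounds the integral in
the statement by $2(\ell_\eta-1)|D|$. This is less than $\eps$ if $\eta$ is
small.
\end{proof}

\subsection{Pulses along reflected rays}

We need the following form of geometric optics.
\begin{enumerate}
\item[(P)] Let $b\in C_c^\infty(\Om)$, and let $\ell$ be smooth and real near
$\supp b$, with $|\nabla\ell|=1$. Suppose that the rays leaving $\supp b$ with
velocity $\nabla\ell$ have only transversal reflections during a compact time
interval $I\ni0$. Then $e^{i\sigma\sqrt A}(be^{-i\nu\ell})=O(\nu^{-\infty})$ as
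$\nu\to+\infty$, uniformly on each compact subset of $I\times\overline\Om$ that
these rays avoid.
\end{enumerate}
This is the propagation of singularities for the Dirichlet wave equation through
transversal reflections \cite[Theorem~24.2.1]{Hormander}. Indeed, by that
theorem and the closed graph theorem, $e^{i\sigma\sqrt A}$ composed with a
microlocal cutoff near the initial covectors is smoothing near such a compact
set.

\begin{proof}[Proof of Proposition~\ref{prop:modulus}]
The set of functions $a$ for which the statement holds is closed in $L^p$. It is
stable under positive multiples and under sums with disjoint supports.

\emph{Step 1. Coordinates.}
Take a point and a ray as in (G). Choose a small hypersurface through the point,
normal to the ray and parametrized by $x'$ in a ball $B\subset\R^{n-1}$ (if
$n=1$, the variable $x'$ is absent). Let $X(x',\ell)$ be the point at arclength
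$\ell$ on the normal ray issued from $x'$, continued by reflection. If $B$ and
$\rho\in(0,1/4)$ are small, there are $L_-\le-1$ and $L_+\ge1$ such that:
\begin{itemize}
\item $X$ is Lipschitz on $B\times[L_--4\rho,L_++4\rho]$, and all reflections
there are transversal;
\item $X$ is a diffeomorphism from $B\times(-4\rho,4\rho)$ onto an open subset
of $\Om$, with volume element $\mathcal J\dd x'\dd\ell$;
\item $X(x',\ell)$ stays in a compact subset of $\omega$ when
$|\ell-L_\pm|\le4\rho$.
\end{itemize}
Such coordinate patches cover almost all of $\Om$, and $\mathcal J$ is smooth
and positive. So it suffices to treat
\[
 a=\mathcal J^{-1/2}\one_{I\times X(B'\times J)},
\]
where $I\Subset(0,T)$ and $J\subset(-\rho,\rho)$ are open intervals and
$B'\Subset B$ is an open box.

Apply Lemma~\ref{lem:planar} with $D=J\times(0,\rho)$ and $L=\max|L_\pm|+1$.
Each strip has horizontal width at most $\rho$, and lies in $|\ell|\le3\rho$ for
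$0\le\sigma\le\rho$. For each strip choose a function
$b_S=b_S(x',\sigma-c_S\ell)$, with profile in $C_c^\infty(B'\times I_S;[0,1])$,
so that
\begin{equation}\label{eq:amplitudes}
 \sum_S\int_{B'\times S^0}(1-b_S)^2<\eps .
\end{equation}
In what follows $N\to\infty$. Constants written $C$ do not depend on $\eps$ or
on the strips; those in $O(\cdot)$ may.

\emph{Step 2. One pulse.}
For a strip $S$, write $c=c_S$ and $\nu=N/c$, and put
\[
 V_S(\sigma)=\mathcal J^{-1/2}b_Se^{-i\nu\ell}\quad(0\le\sigma\le\rho),\qquad
 W_S(\sigma)=e^{i\sigma(\sqrt A-\nu)/c}V_S(0)\quad(\sigma\in\R).
\]
We have $|\nabla\ell|=1$ and $\Delta\ell=\partial_\ell\log\mathcal J$. Hence
$(A-\nu^2)V_S=-2i\nu c\,\partial_\sigma V_S+O(1)$ in $H$, and
\begin{equation}\label{eq:second-order}
 \|(\sqrt A-\nu)^2V_S\|_H\le\nu^{-2}\|(A-\nu^2)^2V_S\|_H=O(1).
\end{equation}
Since $2\nu(\sqrt A-\nu)=A-\nu^2-(\sqrt A-\nu)^2$, it follows that
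$\partial_\sigma V_S=ic^{-1}(\sqrt A-\nu)V_S+O(1/N)$. Therefore
\begin{equation}\label{eq:wkb}
 \|W_S(\sigma)-V_S(\sigma)\|_H=O(1/N)\qquad(0\le\sigma\le\rho).
\end{equation}

Let $\ell_S(\sigma)$ be the midpoint of the section of $S$ at height $\sigma$.
Take $\kappa\in C_c^\infty((L_--\rho,L_++\rho);[0,1])$ equal to $1$ on
$[L_-,L_+]$, and put $\kappa_S=\kappa\circ\ell_S$. Then $\kappa_S=1$ on
$[0,\rho]$. The pulse is
\[
 w_S(t)=e^{i\nu^2t}(\kappa_SW_S)(2Nt),
\]
and direct differentiation gives
\begin{equation}\label{eq:pulse}
 Pw_S=e^{i\nu^2t}\bigl(\kappa_S(\sqrt A-\nu)^2W_S+2iN\kappa_S'W_S\bigr)(2Nt).
\end{equation}
On the support of $\kappa_S'$ the rays lie in a compact subset of $\omega$. By
(P), the last term is $O(N^{-\infty})$ outside $\omega$.

\emph{Step 3. The pulses outside their pieces.}
Let $\widehat X(x',\ell,\sigma)=(\sigma,X(x',\ell))$. We claim that
\begin{equation}\label{eq:density}
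 \kappa_S^2|W_S|^2\rightharpoonup\widehat X_*(\kappa_S^2b_S^2\dd x'\dd\ell\dd\sigma)
\end{equation}
as measures on $\R\times\overline\Om$. Fix $\sigma\in\supp\kappa_S$ and a closed
set $E\subset\overline\Om$. Split the amplitude of $V_S(0)$ smoothly into a part
supported near the points whose rays are in $E$ at time $\sigma$, and a part
supported away from them. Use unitarity for the first part and (P) for the
second. This gives
$\limsup\int_E|W_S(\sigma)|^2\le\int_{X^{-1}(E)}b_S^2\dd x'\dd\ell$. The total
masses agree, so the measures converge weakly for each $\sigma$. Integration in
$\sigma$ proves \eqref{eq:density}.

The sets $\widehat S=\widehat X(B'\times S^0)$ are pairwise disjoint. Put
\[
 \varrho_N=\sum_S(1-\one_{\widehat S})\kappa_S^2|W_S|^2,\qquad
 \mathfrak n=\one_{B'}(x')\one_{[L_--4\rho,L_++4\rho]}(\ell)
 \sum_S\one_{S\setminus S^0}.
\]
By \eqref{eq:wkb} and \eqref{eq:density}, $\varrho_N$ converges weakly to a
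measure $\varrho\le\widehat X_*\mathfrak n$. Let $\alpha=p/2$. For every positive
continuous function $g$ we have
$\varrho_N^\alpha\le\alpha g^{\alpha-1}\varrho_N+(1-\alpha)g^\alpha$. Integrate
over a compact set that contains all the supports, let $N\to\infty$, and take
the infimum over $g$. We obtain
$\limsup\int\varrho_N^\alpha\le\int\varrho_{\rm ac}^\alpha$, where
$\varrho_{\rm ac}$ is the density of the absolutely continuous part of $\varrho$.

Let $j$ be the Jacobian of the Lipschitz map $\widehat X$; it is bounded. By the
area formula, the image of $\{j=0\}$ is a null set, and $\varrho_{\rm ac}$ is at
most the sum of $\mathfrak n/j$ over the preimages. Subadditivity and a second
use of the area formula give
\begin{equation}\label{eq:leak}
 \limsup_{N\to\infty}\int\varrho_N^{p/2}
 \le\int\mathfrak n^{p/2}j^{1-p/2}\le C\eps .
\end{equation}
In particular, caustics cause no difficulty.

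\emph{Step 4. Repetition in time.}
Let $t_k$ run over the points of $I\cap\frac\rho{2N}\mathbb Z$, and set
\[
 w(t)=\sum_{k,S}\epsilon_{k,S}\,w_S(t-t_k),\qquad\epsilon_{k,S}=\pm1 .
\]
For large $N$ we have $w\in Y_0$. Write $w=w^0+w^1$, where in $w^0$ each term is
restricted to the set where $(2N(t-t_k),x)\in\widehat S$. These sets are
disjoint. So Lemma~\ref{lem:planar}, \eqref{eq:amplitudes} and \eqref{eq:wkb}
give $\limsup\||w^0|-a\|_2^2\le C\eps$, whatever the signs. For independent
random signs,
\[
 \mathbb E\|w^1\|_p^p\le\int_Q\bigl(\mathbb E|w^1|^2\bigr)^{p/2}
 \le\sum_k\frac1{2N}\int\varrho_N^{p/2}\le C\int\varrho_N^{p/2}.
\]
By \eqref{eq:leak}, we can choose the signs so that
\begin{equation}\label{eq:modulus-error}
 \limsup_{N\to\infty}\bigl\||w|-a\bigr\|_p\le C(\eps^{1/2}+\eps^{1/p}).
\end{equation}

At each time only $O(1)$ pulses are nonzero. The vectors $V_S(0)$ and
$(\sqrt A-\nu)^2V_S(0)$ are bounded in $H$ by \eqref{eq:second-order}, and their
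scalar products with each eigenfunction are $O(N^{-\infty})$. So they tend to
zero in $D(A)'$. By \eqref{eq:pulse}, $Pw\equiv E_N$, where $E_N$ and $w$ tend
weakly to zero in $L^2(Q)$. Now $w-\Lambda E_N\in\cK$, and $\Lambda E_N\to0$ in
$L^2$ by compactness. Hence $d(w)\to0$. Finally, replace $w$ by a function with
the same argument and with modulus $a$. By \eqref{eq:modulus-error}, this changes
$d$ by an amount that tends to zero with $\eps$.
\end{proof}

\section{Subharmonic relaxation}\label{sec:relaxation}

Subharmonic functions are defined on all of $\CC$ and are not identically
$-\infty$. For $z\in\CC$, set
\begin{multline*}
 \cF(z)=\{F\in\CC:\ \varphi(z)\le\xi\cdot F\text{ for all }\xi\in\CC\\
 \text{and all subharmonic }\varphi\text{ with }\varphi\le\xi\cdot f\text{ on }\CC\}.
\end{multline*}
This set is closed and convex, and it contains $f(z)$.

\begin{definition}\label{def:relaxed}
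A \emph{relaxed trajectory} is a function $u\in Y$ with $Pu\in L^2(Q)$, for
which there are a potential $M$ and constants $C,\delta>0$ such that, almost
everywhere outside $Q_\omega$, one has $|Pu|\le C(1+|u|)$ and
\[
 Pu+Mv\in\cF(u+v)\qquad\text{for all }v\in\CC\text{ with }|v|\le\delta(1+|u|).
\]
\end{definition}

\begin{proposition}\label{prop:relaxation}
Assume \eqref{eq:beta}. If $u$ is a relaxed trajectory on $[0,T]$, then $u(0)$
can be joined to $u(T)$ in time $T$, by a solution that belongs to $Y$.
\end{proposition}

\subsection{Iterated circle means}

Define $G_0(\xi,z)=\xi\cdot f(z)$ and
\[
 G_{k+1}(\xi,z)=\min_{0\le a\le1}\frac1{2\pi}\int_0^{2\pi}
 G_k(\xi,z+ae^{i\vartheta})\dd\vartheta .
\]
These functions are continuous, positively homogeneous in $\xi$, and bounded in
modulus by $C_k|\xi|(1+|z|)^\beta$. They decrease with $k$. For fixed $\xi$, the
limit is upper semicontinuous and satisfies the sub-mean inequality on circles
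of radius at most $1$. So it is either $-\infty$ or a subharmonic minorant of
$\xi\cdot f$. Thus
\begin{equation}\label{eq:envelope}
 \lim_{k\to\infty}G_k(\xi,z)\le\xi\cdot F\qquad\text{whenever }F\in\cF(z).
\end{equation}
We call a sequence $(w_j)$ \emph{$k$-admissible} if $|w_j|\le k$ almost
everywhere and $d(w_j)\to0$.

\begin{lemma}\label{lem:admissible}
\leavevmode
\begin{enumerate}
\item For $u\in L^p(Q)$, $\xi\in L^{q'}(Q)$ and $k\ge0$, there is a
$k$-admissible sequence with $\int_Q\xi\cdot f(u+w_j)\le\int_QG_k(\xi,u)$ for
all $j$.
\item If $(w_j)$ is $k$-admissible and $E\subset(0,T)$ is measurable, then
$(\one_E(t)w_j)$ is $k$-admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $k\ge1$, and let $a(t,x)$ be a measurable minimizer in the definition of
$G_k(\xi,u)$. By Proposition~\ref{prop:modulus}, there is $w$ with $|w|=a$ and
$d(w)<1/j$. By Fubini's theorem, the mean over $\vartheta$ of
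$\int_QG_{k-1}(\xi,u+e^{i\vartheta}w)$ equals $\int_QG_k(\xi,u)$. So for some
constant $\vartheta$,
\[
 \int_QG_{k-1}(\xi,u+e^{i\vartheta}w)\le\int_QG_k(\xi,u).
\]
Repeat the argument with $u+e^{i\vartheta}w$ and $k-1$. After $k$ steps, the sum
$w_j$ of the increments satisfies the inequality, with $|w_j|\le k$ and
$d(w_j)\le k/j$.

(ii) Since the $w_j$ are uniformly bounded, it suffices to show that
$d(\kappa w_j)\to0$ for smooth $\kappa(t)$. Take $\widetilde w_j\in\cK$ with
$\|w_j-\widetilde w_j\|_p\to0$. Then
$\kappa\widetilde w_j-\Lambda(i\kappa'\widetilde w_j)\in\cK$. The second term
tends to zero in $L^2$, because $\widetilde w_j\rightharpoonup0$ in $L^q$.
\end{proof}

\subsection{From the inclusion to the equation}

\begin{proof}[Proof of Proposition~\ref{prop:relaxation}]
For $v,w\in L^p(Q)$, put
\[
 \cN(v,w)=\one_{Q\setminus Q_\omega}\bigl(f(u+v+w)-Pu-Mv\bigr)\in L^q(Q).
\]
We look for $v\in L^p$ and $w\in\cK$ with $v=\Lambda_M\cN(v,w)$. By Vitali's
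theorem,
\begin{equation}\label{eq:unif-cont}
 \|\cN(v+v',w+w')-\cN(v,w)\|_q\to0\quad\text{as }\|v'\|_p+\|w'\|_p\to0,
\end{equation}
uniformly for $v$ in a compact subset of $L^p$ and $w$ in a bounded subset of
$L^\infty$.

\emph{Step 1. A compact convex set.}
Outside $Q_\omega$, let $e_k(t,x)$ be the maximum of
\[
 \bigl(G_k(\xi,u+v)-\xi\cdot(Pu+Mv)\bigr)_+
 \quad\text{over }|\xi|=1,\ |v|\le\delta(1+|u|),
\]
and put $e_k=0$ on $Q_\omega$. By \eqref{eq:envelope} and Dini's theorem,
$e_k\downarrow0$ almost everywhere. Since $e_0\le C(1+|u|)^\beta$, we get
$\|e_k\|_q\to0$. When $|v|>\delta(1+|u|)$ we use $G_k\le G_0$ and
\eqref{eq:beta}. Altogether, outside $Q_\omega$,
\begin{equation}\label{eq:pointwise}
 G_k(\xi,u+v)-\xi\cdot(Pu+Mv)\le|\xi|\bigl(e_k+C_1|v|^\beta\bigr)
 \qquad(\xi,v\in\CC),
\end{equation}
with $C_1$ independent of $k$.

Let $C_2>0$ bound the norm of $\Lambda_M:L^q\to L^p$. As $\beta>1$, we can fix
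$\eps>0$ with $C_1(5C_2\eps)^\beta\le\eps$. We then fix $k$ with
$\|e_k\|_q\le\eps$. Let $C_3$ bound $\|\cN(v,w)\|_q$ for $\|v\|_p\le5C_2\eps$
and $\|w\|_p\le k|Q|^{1/p}+1$. The set
\[
 \mathcal C=\{\|v\|_p\le5C_2\eps\}\cap
 \overline{\{\Lambda_MF:\|F\|_q\le C_3\}}
\]
is nonempty, convex and compact in $L^p$.

\emph{Step 2. Convex combinations of weak limits.}
Fix $v\in\mathcal C$. By Lemma~\ref{lem:admissible}(i) and
\eqref{eq:pointwise}, for each $\xi\in L^{q'}$ there is a $k$-admissible
sequence with
\[
 \int_Q\xi\cdot\cN(v,w_j)\le2\eps\|\xi\|_{q'} .
\]
By the Hahn--Banach theorem, some finite convex combination of weak limits of
$\cN(v,w_j)$, along $k$-admissible sequences, has $L^q$ norm less than $3\eps$.
By \eqref{eq:unif-cont} and a diagonal extraction, we may assume that these weak
limits exist at every point of $\mathcal C$. They are then continuous maps from
$\mathcal C$ to $L^q$, so the inequality persists near $v$.

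We use a finite cover of $\mathcal C$ and a partition of unity. This gives
finitely many $k$-admissible sequences $(w^i_j)_j$, continuous maps
$\Gamma_i:\mathcal C\to L^q$, and continuous weights $\lambda_i\ge0$ with
$\sum_i\lambda_i=1$, such that for all $v\in\mathcal C$
\[
 \cN(v,w^i_j)\rightharpoonup\Gamma_i(v),\qquad
 \Bigl\|\sum_i\lambda_i(v)\Gamma_i(v)\Bigr\|_q<3\eps .
\]

\emph{Step 3. Switching in time.}
Let $E^m_i(v)$ be the set of $t\in(0,T)$ such that the fractional part of $mt$
lies in $[\sum_{l<i}\lambda_l(v),\sum_{l\le i}\lambda_l(v))$. Put
\[
 w_{j,m}(v)=\sum_i\one_{E^m_i(v)}w^i_j .
\]
This is continuous from $\mathcal C$ to $L^p$, and $|w_{j,m}(v)|\le k$. We have
the weak convergences
\[
 \cN(v,w_{j,m}(v))\underset{j\to\infty}{\rightharpoonup}
 \sum_i\one_{E^m_i(v)}\Gamma_i(v)\underset{m\to\infty}{\rightharpoonup}
 \sum_i\lambda_i(v)\Gamma_i(v).
\]
All these maps are equicontinuous in $v$. After the compact operator $\Lambda_M$
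is applied, the convergences are therefore strong and uniform on $\mathcal C$.
In the same way, Lemma~\ref{lem:admissible}(ii) gives $d(w_{j,m}(v))\to0$ as
$j\to\infty$, uniformly on $\mathcal C$.

Let $0<\eta<1$. Taking first $m$ and then $j$ large, we obtain
\[
 \|\Lambda_M\cN(v,w_{j,m}(v))\|_p\le4C_2\eps,\qquad
 \dist_{L^p}(w_{j,m}(v),\cK)<\eta\qquad(v\in\mathcal C).
\]
Since $\cK$ is convex, another partition of unity gives a continuous map
$w:\mathcal C\to\cK$ with $\|w(v)-w_{j,m}(v)\|_p<\eta$. If $\eta$ is small,
\eqref{eq:unif-cont} shows that $v\mapsto\Lambda_M\cN(v,w(v))$ maps $\mathcal C$
continuously into itself. By Schauder's theorem it has a fixed point $v$.

\emph{Step 4. Regularity.}
We have $v\in L^2$, and $u+w(v)\in Y\subset L^{2\beta}$. Suppose that $v\in L^b$
with $2\le b<2\beta$. Then $\cN(v,w(v))\in L^{b/\beta}$, and \eqref{eq:gain}
gives $v\in L^{\tilde b}$ with
\[
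 \frac1b-\frac1{\tilde b}=\frac1{n+2}-\frac{\beta-1}b
 \ge\frac1{n+2}-\frac{\beta-1}2>0 .
\]
After finitely many steps, $v\in L^{2\beta}$. Hence $\cN(v,w(v))\in L^2$ and
$v\in Y_0$. The function $y=u+v+w(v)\in Y$ has the same endpoints as $u$, and
\[
 Py\equiv Pu+Mv+\cN(v,w(v))\equiv f(y).
\]
The control is $h=Py-f(y)$.
\end{proof}

\section{Relaxed trajectories at the logarithmic threshold}\label{sec:trajectory}

\subsection{Affine selections}

\begin{lemma}\label{lem:dichotomy}
Under \eqref{eq:beta}, at least one of the following holds:
\begin{enumerate}
\item there is a real-linear map $M$ with $f(0)+Mz\in\cF(z)$ for all $z$;
\item there is $e\in\CC$, $|e|=1$, with $\cF(z)+[0,\infty)e\subset\cF(z)$ for
all $z$.
\end{enumerate}
If $f$ is odd, then \textup{(i)} holds.
\end{lemma}

\begin{proof}
The set $\mathcal B$ of all $\xi$ such that $\xi\cdot f$ has a subharmonic
minorant is a convex cone. If $\mathcal B\ne\CC$, it lies in a half-plane
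$\{\xi\cdot e\ge0\}$, and (ii) holds.

Suppose that $\mathcal B$ is a real subspace. This is so if $\mathcal B=\CC$, or
if $f$ is odd. For $\xi\in\mathcal B$, take subharmonic functions
$\varphi_\pm\le\pm\xi\cdot f$. Their sum is bounded above on $\CC$, hence
constant. So $\varphi_\pm$ are harmonic, and they are affine because $\beta<2$.
Thus $\xi\cdot f$ is the sum of a linear and a bounded function. The linear part
depends linearly on $\xi\in\mathcal B$, and we write it as $\xi\cdot Mz$. If
$\varphi\le\xi\cdot f$ is subharmonic, then $\varphi(z)-\xi\cdot Mz$ is bounded
above. It is therefore equal to the constant $\varphi(0)\le\xi\cdot f(0)$. This
proves (i).
\end{proof}

In case (ii) we need selections that are affine on discs. For $0<r\le R$, put
\begin{gather*}
 k_r(w)=\frac{r^2}{\pi(r^2+|w|^2)^2},\qquad m(r)=(f*k_r)(0),\\
 M(r)=D(f*k_r)(0),\qquad m_1(r,R)=\int_r^R\frac{m'(\rho)}\rho\dd\rho .
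\end{gather*}

\begin{lemma}\label{lem:selection}
Assume \eqref{eq:beta}. If $0<r\le R$, $2|z|+\lambda\le r$ and
$2|v|\le\lambda$, then
\begin{equation}\label{eq:selection}
 m(r)+M(r)z+\lambda m_1(r,R)+M(R)v\in\cF(z+v).
\end{equation}
\end{lemma}

\begin{proof}
Denote the left side by $\mathcal L(f)$. We have $|\nabla k_r|\le2k_r/r$ and
\[
 m_1(r,R)=\frac{m(R)}R-\frac{m(r)}r+\int_r^R\frac{m(\rho)}{\rho^2}\dd\rho .
\]
So $\mathcal L$ is integration against a density that is $O(|w|^{-4})$ and is at
least
\[
 \Bigl(1-\frac{2|z|+\lambda}r\Bigr)k_r+\frac{\lambda-2|v|}R\,k_R\ge0 .
\]
It therefore suffices to show that $\varphi(z+v)\le\mathcal L(\varphi)$ for
every subharmonic $\varphi\le C(1+|w|)^\beta$. Equality holds for affine
functions.

By the Hadamard representation \cite[Theorem~4.2]{HK}, such a $\varphi$ is an
affine function plus the integral, against its Riesz measure in $\zeta$, of the
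kernels
\[
 \log|w-\zeta|\quad(|\zeta|\le1),\qquad
 \log|1-w/\zeta|+\Real(w/\zeta)\quad(|\zeta|>1).
\]
The integral of their positive parts is $O(1+|w|^{\beta'})$ for
$\beta<\beta'<2$, so the order of integration may be exchanged. We are reduced
to $\varphi(w)=\log|w-\zeta|$.

For this function, $(\varphi*k_r)(w)=\frac12\log(r^2+|w-\zeta|^2)$. Form $m$,
$M$ and $m_1$ with $\varphi$ in place of $f$. For $|w|\le r$, the inequality
$\log t\le t-1$ gives
\[
 \varphi(w)-m(r)\le\frac{|w|^2-2w\cdot\zeta-r^2}{2(r^2+|\zeta|^2)}
 \le-\frac{w\cdot\zeta}{r^2+|\zeta|^2}=M(r)w .
\]
Moreover,
\[
 |M'(\rho)|=\frac{2\rho|\zeta|}{(\rho^2+|\zeta|^2)^2}
 \le\frac1{\rho^2+|\zeta|^2}=\frac{m'(\rho)}\rho ,
\]
and so $M(r)v\le M(R)v+\lambda m_1(r,R)$. We conclude by taking $w=z+v$.
\end{proof}

\subsection{Construction of the trajectory}\label{subsec:construction}

We now assume \eqref{eq:log2}. Differentiating the kernels, we find for $r\ge1$
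and $j\ge0$
\begin{equation}\label{eq:symbols}
 r^{-1}|(r\partial_r)^jm(r)|+|(r\partial_r)^jM(r)|\le C_j\log^2(2+r).
\end{equation}
Fix $u_*\in C^\infty(\overline\Om)\cap H^1_0$ such that
\begin{equation}\label{eq:collar}
 -\Delta u_*=m(1)+M(1)u_*+1\qquad\text{near }\partial\Om .
\end{equation}
To obtain it, solve the Dirichlet problem in a thin collar, where it is coercive
by Poincar\'e's inequality, and multiply by a cutoff.

\begin{proposition}\label{prop:trajectory}
Assume \eqref{eq:log2}, and that Lemma~\ref{lem:dichotomy}\textup{(ii)} holds
with $e=1$. Let $z_0,z_1\in u_*+C_c^\infty(\Om)$. For every sufficiently small
$T$, there is a relaxed trajectory from $z_0$ to $z_1$ in time $T$.
\end{proposition}

\begin{proof}
\emph{Step 1. Weights.}
Take small open balls $\omega_0\Subset\omega_1\Subset\omega$. There is
$\psi\in C^\infty(\overline\Om)$ with $\psi>0$ in $\Om$, $\psi=0$ on
$\partial\Om$, and $\nabla\psi\ne0$ on $\overline\Om\setminus\omega_0$. It is
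obtained by moving the critical points of a Morse function into $\omega_0$
\cite[Lemma~1.1]{FI}. Choose $c>0$ so small that on $\{\psi\le3c\}$ we have
$z_0=z_1=u_*$, $|u_*|\le1/8$ and \eqref{eq:collar}. If
$\partial\Om=\varnothing$, we take this set empty. Choose
$\zeta_1,\zeta_2\in C_c^\infty(\Om;[0,1])$ with $\zeta_1=1$ near $\{\psi\ge c\}$
and $\zeta_2=1$ on $\supp\zeta_1$.

We use two large parameters. First $\mu$ is fixed, and then $s\to\infty$.
Constants written $C$ are independent of both; those in $O(\cdot)$ may depend on
$\mu$. Put
\[
 \phi=e^{\mu\psi},\qquad\Phi=s(\phi-e^{2\mu c}),\qquad W=e^\Phi,\qquad
 \gamma=|\nabla\phi|^2 .
\]
The weight $W$ is exponentially small in $s$ on $\{\psi\le c\}$, and
exponentially large on $\{\psi\ge3c\}$. Outside $\omega_0$,
\begin{equation}\label{eq:gamma}
 \phi^2\le C\mu^{-2}\gamma ,
\end{equation}
and we may assume $\gamma\ge20$ there.

We work on the time interval $|t|\le s^{-2}$, so that $T=2s^{-2}$, and we write
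$\theta=s^2t$. Let $u_0=\frac{1-\theta}2z_0+\frac{1+\theta}2z_1$ and
\[
 D=Pu_0-m(1)-M(1)u_0-1 .
\]
Then $D=0$ on $\{\psi\le3c\}$, and all its spatial derivatives are $O(s^2)$. So
$D/W$ and its spatial derivatives are exponentially small.

\emph{Step 2. Profiles.}
A \emph{profile} is a function $Z(x,\theta,\sigma)$, depending on $s$ and
defined for $x\in\overline\Om\setminus\omega_0$, $|\theta|\le1$ and
$\sigma<\Phi(x)+1$, all of whose derivatives in $(x,\sigma)$, including the one
of order zero, are continuous and $O(e^\sigma)$ uniformly in $s$. We set
$Z^\sharp(t,x)=Z(x,s^2t,\Phi(x))$. If $\partial_\theta Z$ is also a profile,
then $PZ^\sharp=s^2(P_0Z+s^{-1}P_1Z)^\sharp$, where
\[
 P_0=i\partial_\theta-\gamma\partial_\sigma^2,\qquad
 P_1=-2\nabla\phi\cdot\nabla_x\partial_\sigma-(\Delta\phi)\partial_\sigma
 -s^{-1}\Delta_x .
\]
The operator $P_1$ maps profiles to profiles.

Let $S=\sech(\gamma\theta/4)$, $S_0=\sech(\gamma/4)\le1/5$ and
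$\rho=(S-S_0)^2$. The leading profile is
\[
 Z_*=-e^\sigma(\rho+i\gamma^{-1}\partial_\theta\rho).
\]
It vanishes at $\theta=\pm1$, it satisfies $|Z_*|\le\frac32e^\sigma S^2$, and
\begin{equation}\label{eq:positive}
 P_0Z_*=\gamma e^\sigma(\rho+\gamma^{-2}\partial_\theta^2\rho)
 \ge\frac\gamma{16}e^\sigma S^2 .
\end{equation}
Indeed, $8\gamma^{-2}\partial_\theta^2\rho=S^2(1-S^2)+(S-S_0)S(1-2S^2)$. This is
at least $S^2/2$ when $S^2\le1/2$. When $S^2>1/2$ it is at least $-1$, and then
$\rho>1/4$.

\emph{Step 3. The selection.}
Fix a probability density $\chi_1\in C_c^\infty(2,3)$, and set
\begin{gather*}
 r=1+5\zeta_1e^\sigma S^2,\qquad\lambda=s^{-2}e^\sigma,\qquad
 m_*=\zeta_2\int m_1(r,e^{s\phi a})\chi_1(a)\dd a,\\
 M_*=(1-\zeta_2)M(1)+\zeta_2\int M(e^{s\phi a})\chi_1(a)\dd a .
\end{gather*}
For large $s$ we have $\log(2+r)\le2s\phi$. Also $r=1$ wherever $\zeta_2\ne1$.
Averaging \eqref{eq:selection} over $R$, we therefore get
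\begin{equation}\label{eq:averaged}
 m(r)+M(r)z+\lambda m_*+M_*v\in\cF(z+v)
 \quad\text{if }2|z|+\lambda\le r,\ 2|v|\le\lambda .
\end{equation}
The map $M_*$ depends only on $x$, so it is a potential. After the substitution
$a'=s\phi a$, derivatives in $x$ fall on the density. Thus \eqref{eq:symbols}
gives
\begin{equation}\label{eq:Mstar}
 |M_*|\le Cs^2\phi^2,\qquad|\nabla M_*|\le C\mu s^2\phi^2,\qquad
 \|M_*\|_{C^j}=O(s^2)\quad(j\ge0).
\end{equation}
Define
\begin{gather*}
 \widetilde M=s^{-2}M(r),\qquad F_0=s^{-2}\bigl(m(r)-m(1)\bigr),\\
 F_1=s^{-1}\bigl((M(r)-M(1))u_0+\lambda m_*\bigr).
\end{gather*}
Every derivative of $r$ in $(x,\sigma)$ of positive order is
$O(\min\{e^\sigma,r\})$, because $\sigma<0$ where $\psi\le c$. By
\eqref{eq:symbols}, $\widetilde M$ and $s^{-3}m_*$ are then $O(1)$ with all
their derivatives in $(x,\sigma)$. Moreover, $F_0$ and $F_1$ are profiles that
vanish for $x\notin\supp\zeta_2$. For each fixed $x$, introduce the norm
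\[
 [Z]=\max_{0\le j\le2}\ \sup_{\theta,\sigma}\
 \frac{|\partial_\sigma^jZ|}{e^\sigma S^2}.
\]
Since $\partial_\sigma r=r-1$, the bounds \eqref{eq:symbols} also give
\begin{equation}\label{eq:small}
 [F_0]\le C\phi^2,\qquad[\widetilde MZ]\le C\phi^2[Z].
\end{equation}
Here, and in \eqref{eq:Mstar}, the exponent $2$ of \eqref{eq:log2} is used. By
\eqref{eq:gamma}, these terms are small compared with \eqref{eq:positive}.

\emph{Step 4. The imaginary part, to any order in $1/s$.}
Fix a probability density $\chi_0\in C_c^\infty(-1,1)$. For a real profile $E$,
put $\langle E\rangle=\int_{-1}^1E\dd\theta$ and
\[
 \cT_0E=\int_{-1}^\theta\bigl(E-\gamma\chi_0(\gamma\theta')\langle E\rangle\bigr)\dd\theta'
 -i\chi_0(\gamma\theta)\,\partial_\sigma^{-2}\langle E\rangle,
 \qquad\partial_\sigma^{-1}=\int_{-\infty}^\sigma .
\]
Then $\cT_0E$ and $\partial_\theta\cT_0E$ are profiles, $\cT_0E=0$ at
$\theta=\pm1$, and $\Imag P_0\cT_0E=E$. We have
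$\int_{|\theta|}^\infty S^2\le C\gamma^{-1}S(\theta)^2$, and $S\ge1/2$ on the
support of $\chi_0(\gamma\theta)$. Integrating from the nearer endpoint
$\theta=\pm1$, we find
\begin{equation}\label{eq:T}
 [\cT_0E]\le C\gamma^{-1}[E],\qquad|P_0\cT_0E|\le C[E]e^\sigma S^2 .
\end{equation}
By \eqref{eq:gamma} and \eqref{eq:small}, the operator
$\mathcal M:E\mapsto\Imag(\widetilde M\cT_0E)$ has norm at most
$C\mu^{-2}\le1/2$ for $[\,\cdot\,]$. Put
\[
 \cT=\cT_0\sum_{j\ge0}\mathcal M^j .
\]
The series maps profiles to profiles. Indeed, the iterated commutators of
$\mathcal M$ with $\partial_x$ and $\partial_\sigma$ have norm $O(1)$, so the
derivatives of order $l$ of the $j$th term are $O((1+j)^l2^{-j}e^\sigma)$. The
operator $\cT$ acts separately at each $x$, it satisfies \eqref{eq:T}, and
$\Imag(P_0-\widetilde M)\cT E=E$.

For an integer $N\ge1$ to be chosen, define
\begin{gather*}
 Z_0=\zeta_1Z_*+\cT\Imag(F_0+\zeta_1\widetilde MZ_*),\qquad
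 Z_1=\cT\Imag(F_1-P_1Z_0),\\
 Z_{j+1}=-\cT\Imag P_1Z_j\quad(j\ge1),\qquad Z=\sum_{j=0}^Ns^{-j}Z_j,\\
 \Xi=(P_0+s^{-1}P_1-\widetilde M)Z-F_0-s^{-1}F_1 .
\end{gather*}
The profiles $Z$ and $\Xi$ vanish for $x\notin\supp\zeta_2$, and $Z=0$ at
$\theta=\pm1$. Since $P_0Z_*$ is real,
\begin{equation}\label{eq:imag}
 \Imag\Xi=s^{-N-1}\Imag P_1Z_N .
\end{equation}
Where $\zeta_1=1$, \eqref{eq:positive}, \eqref{eq:small} and \eqref{eq:T} give
$\Real\Xi\ge(\gamma/16-C\phi^2-O(s^{-1}))e^\sigma S^2$. Hence, for $\mu$ large
and then $s$ large,
\begin{equation}\label{eq:real}
 |Z|\le2e^\sigma S^2,\qquad
 \Real\Xi\ge\frac\gamma{32}e^\sigma S^2\quad\text{where }\psi\ge c .
\end{equation}

\emph{Step 5. Exact removal of the imaginary part.}
Let $E=\Imag(D+s^2\Xi^\sharp)$. It vanishes near $\partial\Om$. By
\eqref{eq:imag}, the spatial derivatives of $E/W$ of order $j$ are
$O(s^{j+1-N})$. Write $\Imag M_*(a+ib)=V_1a+V_2b$ for real $a,b$, and put
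\[
 E_1(x)=\frac{\int e^{-V_1t}E\dd t}{\int e^{-V_1t}\chi_0(s^2t)\dd t},
\]
where the integrals are over $|t|\le s^{-2}$. By \eqref{eq:Mstar}, $V_1t$ is
$O(1)$ with all its spatial derivatives. Also by \eqref{eq:Mstar},
Lemma~\ref{lem:elliptic} applies to $V_2$ when $\mu$ is large. We apply it to
$E_1$, multiplied by a cutoff that vanishes near $\overline{\omega_0}$ and equals
$1$ outside $\omega_1$. This gives a real function $B$, vanishing on
$\partial\Om$, with $(\Delta+V_2)B=E_1$ outside $\omega_1$. There we set
\[
 v=\int_{-s^{-2}}^te^{V_1(t-t')}\bigl(\chi_0(s^2t')E_1-E(t')\bigr)\dd t'
 +i\chi_0(s^2t)B .
\]
This function vanishes on $\partial\Om$ and at $t=\pm s^{-2}$. If $v=a+ib$, then
\[
 \Imag(P-M_*)v=(\partial_t-V_1)a-(\Delta+V_2)b=-E .
\]
Only a fixed power of $s$ has been lost in this step. That is,
$|v|+|(P-M_*)v|=O(s^{N_0-N}W)$, where $N_0$ depends only on $n$. We choose
$N\ge N_0+3$, so that
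\begin{equation}\label{eq:v}
 |v|+|(P-M_*)v|=O(s^{-3}W).
\end{equation}

\emph{Step 6. Conclusion.}
Let $\zeta_3(x)$ be smooth, equal to $0$ near $\overline{\omega_1}$ and to $1$
near $K_\omega$. Put
\[
 u=u_0+\zeta_3(Z^\sharp+v).
\]
Then $u\in Y$ goes from $z_0$ to $z_1$, and $u$ and $Pu$ are bounded. We check
the inclusion outside $\omega$. There $u=z+v$ with $z=u_0+Z^\sharp$, and we
evaluate $r,\lambda,m_*$ at $\sigma=\Phi(x)$.

For large $s$ we have $2|z|+\lambda\le r$. On $\{\psi\le c\}$ this holds because
$|u_0|\le1/8$ and $W$ is small. On $\{\psi\ge c\}$ it follows from
\eqref{eq:real}, since at each point either $|u_0|\le1/8$ or $W$ is
exponentially large. By \eqref{eq:v}, we also have $4|v|\le\lambda$. Finally,
\[
 g:=Pu-\bigl(m(r)+M(r)z+\lambda m_*+M_*v\bigr)=1+D+s^2\Xi^\sharp+(P-M_*)v
\]
is real, by Step~5. On $\{\psi\le c\}$ it equals $1+O(s^2W)$. On $\{\psi\ge c\}$
it is at least $s^2\gamma S^2W/32-O(W)$. So $g\ge0$ for large $s$. By
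\eqref{eq:averaged} and the hypothesis on $\cF$,
\[
 Pu+M_*v'\in\cF(u+v')\qquad\text{whenever }|v'|\le\tfrac14s^{-2}\min W .
\]
Since $u$ is bounded, it is a relaxed trajectory.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Controllability}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assumption~\ref{ass:f} implies \eqref{eq:beta} for every $\beta$ in the stated
range. We first show that any $z_0,z_1\in u_*+C_c^\infty(\Om)$ can be joined in
any time $T'>0$.

Suppose that Lemma~\ref{lem:dichotomy}(i) holds, and let $u_0$ be the affine
path from $z_0$ to $z_1$. Then
\[
 u=u_0+\Lambda_M\bigl(f(0)-(P-M)u_0\bigr)
\]
satisfies $Pu\equiv f(0)+Mu$. It is a relaxed trajectory, and
Proposition~\ref{prop:relaxation} applies.

Otherwise Lemma~\ref{lem:dichotomy}(ii) holds. Replacing $y$ by $\bar ey$ and
$f$ by $\bar ef(e\,\cdot)$ from the outset, we may assume that $e=1$. For a
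large integer $J$, Propositions~\ref{prop:trajectory} and~\ref{prop:relaxation}
join $z_0$ to $z_1$, and $z_1$ to itself, in time $T'/J$. We concatenate $J$
such solutions.

Now take $\beta=1$ in case (i) of the theorem, and take $\beta>1$ close to $1$,
with $2\beta\le r$, in case (ii). Lemma~\ref{lem:regularize} joins $y_0$ to some
$z_0\in u_*+C_c^\infty(\Om)$ in a time less than $T/3$. Apply the same lemma to
$\overline{y_1}$, $\overline{u_*}$ and the nonlinearity $\overline{f(\bar z)}$.
After conjugation and reversal of time, it joins some
$z_1\in u_*+C_c^\infty(\Om)$ to $y_1$ in a time less than $T/3$. In the
remaining time we join $z_0$ to $z_1$. If $n=1$, each of the three parts belongs
to $L^4$, because $\cX_4=H$ and $Y\subset L^6$.
\end{proof}

\begin{remark}
The bound \eqref{eq:log2} was used only in case (ii) of
Lemma~\ref{lem:dichotomy}. So if $f$ is continuous and odd, the growth
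\eqref{eq:beta} is enough to join any two states of $\cX_{2\beta}$ in any time.
\end{remark}

\subsection{Optimality of the exponent}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Take $x_0\in\Om\setminus\overline\omega$ and a small $\eps\in(0,T)$. Put
$\delta=\eps^2-t^2-\dist(x,x_0)^2$, and let $\varphi=\exp(-\delta^{-k})$ where
$\delta>0$ and $\varphi=0$ elsewhere. Here $k>2/(\alpha-2)$. Then
$b=|P\varphi|/\varphi\le C\delta^{-2k-2}$. For all $z$,
\[
 b|z|-f(z)\le b\exp(b^{1/\alpha}).
\]
Test \eqref{eq:main} with $\varphi$, which vanishes on $Q_\omega$, and take real
parts. Every solution on $[0,T]$ satisfies
\[
 -\int_\Om\varphi(0)\Imag y_0\le\int_{Q\cap\{\delta>0\}}\bigl(b|y|-f(y)\bigr)\varphi
 \le\int_{\{\delta>0\}}b\exp\bigl(b^{1/\alpha}-\delta^{-k}\bigr).
\]
The last integral is finite, since $(2k+2)/\alpha<k$, and it does not depend on
$y_0$ or $h$. So for $y_0=-iR\varphi(0)$ with $R$ large, no control gives a
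solution on $[0,T]$. Since $f(0)=0$, a solution that reaches $0$ could be
continued by zero for all time. Hence $y_0$ cannot be joined to $0$.
\end{proof}

\subsection{The logarithmic equation with \texorpdfstring{$L^2$}{L2} endpoints}
\label{subsec:lognls}

Let $f(z)=\lambda z\log|z|^2$. We recall the Cauchy theory of $Py=f(y)+G$; see
\cite{CH,CHO}. For $y(0)\in H^1_0$ and $G\in L^1(0,T;H^1_0)$, there is a unique
solution that is bounded in $H^1_0$. If $G=0$, it satisfies
$\|y(t)\|_{H^1}\le e^{2|\lambda|t}\|y(0)\|_{H^1}$. This follows from
\eqref{eq:one-sided} and its infinitesimal form, by Lipschitz truncation and the
Galerkin method, on any compact manifold. The difference $z$ of two solutions,
with sources $G_1$ and $G_2$, satisfies
\begin{equation}\label{eq:energy}
 \|z(t)\|_H^2\le\|z(0)\|_H^2
 +\int_0^t\bigl(4|\lambda|\|z\|_H^2+2\Imag\langle G_1-G_2,z\rangle\bigr)\dd t' .
\end{equation}
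So the solution map extends to a Lipschitz map from $H\times L^1(0,T;H)$ to
$C([0,T];H)$. Its values are the \emph{$L^2$ solutions}. They solve the equation
in distributions and satisfy \eqref{eq:energy}. By \eqref{eq:one-sided}, they
include the solutions of Definition~\ref{def:join}.

\begin{proof}[Proof of Theorem~\ref{thm:lognls}]
The equation is invariant under conjugation combined with reversal of time. By
Theorem~\ref{thm:main}(ii), it is therefore enough to steer a given $y_0\in H$
into $H^{1/8}(\Om)$ in a time at most $2\tau_0$, for any $\tau_0\in(0,1/2)$.

Let $\mathcal E=(H,H^1_0)_{1/4,\infty}\subset H^{1/8}(\Om)$, with the norm
\[
 \|x\|_{\mathcal E}=\sup_{a>0}a^{-1/4}\inf_{x'\in H^1_0}
 \bigl(\|x-x'\|_H+a\|x'\|_{H^1}\bigr).
\]
By the two estimates just recalled, the uncontrolled flow $\Sigma(t)$ satisfies
$\|\Sigma(t)x\|_{\mathcal E}\le e^{2|\lambda|t}\|x\|_{\mathcal E}$.

Let $\Pi_N$ be the spectral projection onto $\sqrt A>2N$, and let
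$\|F\|_-=\|(1+A)^{-1/4}F\|_H$. For $N\ge1$ and $\tau\in\R$,
\begin{equation}\label{eq:high}
 \|\Pi_Nv\|_H\le CN^{-1/2}\|(A-\tau)v\|_-+C\|v\|_{L^2(\omega)} .
\end{equation}
Indeed, let $N'=\max\{N,|\tau|^{1/2}\}$. The spectral theorem bounds
$\Pi_{N'}v$ by the first term. If $N'>N$, we apply \eqref{eq:resolvent} to
$(1-\Pi_{N'})v$.

We construct times $t_j$ and decompositions $y(t_j)=x_j+e_j$ with
$x_j\in\mathcal E$ and $\|e_j\|_H\le4^{-j}$. We start from $t_0=0$ and any such
decomposition of $y_0$. Let $\tau_j=2^{-j}\tau_0$ and $\gamma_j=C_0/\tau_j$. On
$I_j=[t_j,t_j+\tau_j]$, consider the feedback
\[
 h=-i\gamma_jz,\qquad z(t)=y(t)-\Sigma(t-t_j)x_j .
\]
The closed loop is solved by contraction. By \eqref{eq:energy},
\[
 \sup_{I_j}\|z\|_H^2+\gamma_j\|z\|_{L^2(I_j\times\omega)}^2\le C16^{-j},
 \qquad\text{so}\quad\|h\|_{L^2(I_j\times\omega)}^2=O(8^{-j}).
\]
Here $C$ does not depend on $C_0$, and all constants are independent of $j$. In
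particular, $y$ and the $x_j$ stay bounded in $H$.

Take $\kappa\in C_c^\infty(I_j;[0,1])$ equal to $1$ on the middle third, with
$|\kappa'|\le C/\tau_j$. The norm $\|f(\cdot)\|_-$ is bounded on bounded subsets
of $H$, and $(\gamma_j+\tau_j^{-1})4^{-j}=O(1)$. Hence
$\|P(\kappa z)(t)\|_-=O(1)$. Apply \eqref{eq:high} to the Fourier transform of
$\kappa z$ in time, and use Plancherel's theorem. There is a time $t_{j+1}$ in
the middle third of $I_j$ with
\[
 \|\Pi_Nz(t_{j+1})\|_H\le O(N^{-1/2})+CC_0^{-1/2}4^{-j}.
\]
This is at most $4^{-j-1}$ if $C_0$ is large and $N=C_116^j$ with $C_1$ large.
We stop the feedback at $t_{j+1}$ and put $e_{j+1}=\Pi_Nz(t_{j+1})$. The
remaining part of $z(t_{j+1})$ has norm $O(N^{1/4}4^{-j})$ in $\mathcal E$. Thus
\[
 \|x_{j+1}\|_{\mathcal E}\le e^{2|\lambda|\tau_j}\|x_j\|_{\mathcal E}+O(2^{-j}),
\]
and $(x_j)$ is bounded in $\mathcal E$. The times increase to some
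$t_\infty\le2\tau_0$, and the concatenated control belongs to $L^2$. By
continuity, $y(t_\infty)$ is the limit of the $x_j$ in $H$. It therefore belongs
to $\mathcal E$.
\end{proof}

\appendix
\section{Verification of the weighted elliptic estimate}\label{app:elliptic}

We keep the notation $\psi,\phi,W,\omega_0,\omega_1$ of
Section~\ref{subsec:construction}. The computation is the classical one of
\cite{FI}, with the potential kept in the symmetric part of the operator.

\begin{lemma}\label{lem:elliptic}
Let $V\in C^\infty(\overline\Om;\R)$ depend on $\mu$ and $s$ and satisfy the
bounds \eqref{eq:Mstar}. Let $\mu$ be large, and then $s$ large. For every real
$E\in C^\infty(\overline\Om)$ there is a real $B\in D(A)$, smooth outside
$\overline{\omega_0}$, such that $(\Delta+V)B=E$ outside $\overline{\omega_0}$
and
\[
 \|B/W\|_{C^2(\overline\Om\setminus\omega_1)}
 \le C_\mu s^{N_1}\|E/W\|_{C^{n+2}(\overline\Om)},
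\]
where $N_1$ depends only on $n$.
\end{lemma}

\begin{proof}
For real $\varphi\in D(A)$, put $z=W\varphi$. Then
$W(\Delta+V)\varphi=L_1z+L_2z$, where
\[
 L_1=\Delta+s^2|\nabla\phi|^2+V,\qquad L_2=-2s\nabla\phi\cdot\nabla-s\Delta\phi .
\]
Integration by parts gives
\begin{align*}
 2\langle L_1z,L_2z\rangle={}&4s\int D^2\phi(\nabla z,\nabla z)
 -2s\int_{\partial\Om}\partial_\nu\phi\,|\partial_\nu z|^2\\
 &+\int\bigl(4s^3D^2\phi(\nabla\phi,\nabla\phi)+2s\nabla\phi\cdot\nabla V
 -s\Delta^2\phi\bigr)z^2 .
\end{align*}
The boundary term is nonnegative, because $\partial_\nu\psi\le0$. Moreover,
\begin{gather*}
 D^2\phi\ge-C\mu\phi,\qquad|s\nabla\phi\cdot\nabla V|\le Cs^3\mu^2\phi^3,\\
 D^2\phi(\nabla\phi,\nabla\phi)\ge\mu^4\phi^3|\nabla\psi|^4-C\mu^3\phi^3 .
\end{gather*}
Pairing $L_1z$ with $s\mu\phi z$ and using Young's inequality, we get
\[
 4Cs\mu\int\phi|\nabla z|^2\le\|L_1z\|_H^2
 +\int\bigl(C's^3\mu^3\phi^3+O(s^2)\bigr)z^2 .
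\]
Therefore
\[
 \|W(\Delta+V)\varphi\|_H^2\ge
 \int\bigl(4s^3\mu^4\phi^3|\nabla\psi|^4-Cs^3\mu^3\phi^3-O(s^2)\bigr)z^2 .
\]
Since $\nabla\psi\ne0$ outside $\omega_0$, for large $\mu$ and then large $s$ we
obtain
\[
 \|W\varphi\|_H\le C_\mu\bigl(\|W(\Delta+V)\varphi\|_H
 +\|W\varphi\|_{L^2(\omega_0)}\bigr).
\]
By duality, there are real functions $B$ and $g$ such that
\[
 \int_\Om B(\Delta+V)\varphi=\int_\Om(E+\one_{\omega_0}g)\varphi
 \quad\text{for all }\varphi,\qquad
 \|B/W\|_H+\|g/W\|_{L^2(\omega_0)}\le C_\mu\|E/W\|_H .
\]
As $A$ is self-adjoint, $B\in D(A)$. Outside $\overline{\omega_0}$, the function
$\widetilde B=B/W$ solves
\[
 \Delta\widetilde B+2\nabla\Phi\cdot\nabla\widetilde B
 +(\Delta\Phi+|\nabla\Phi|^2+V)\widetilde B=E/W,
\]
and it vanishes on $\partial\Om$. The lower-order coefficients are $O(s^2)$ in
every $C^j$. Local elliptic estimates for $\Delta$, up to the boundary, gain one
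derivative at a time at the cost of a factor $O(s^4)$. The Sobolev embedding
then gives the stated bound.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{Aronszajn} N. Aronszajn, A unique continuation theorem for solutions of
elliptic partial differential equations or inequalities of second order,
\emph{J. Math. Pures Appl.} 36 (1957), 235--249.

\bibitem{BLR} C. Bardos, G. Lebeau and J. Rauch, Sharp sufficient conditions for
the observation, control, and stabilization of waves from the boundary,
\emph{SIAM J. Control Optim.} 30 (1992), 1024--1065.

\bibitem{BuSch} S. Bu and W. Schachermayer, Approximation of Jensen measures by
image measures under holomorphic functions and applications,
\emph{Trans. Amer. Math. Soc.} 331 (1992), 585--608.

\bibitem{BDLR} N. Burq, B. Dehman and J. Le Rousseau, Measure and continuous
vector field at a boundary I: propagation equations and wave observability,
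preprint, 2024.

\bibitem{BZ} N. Burq and M. Zworski, Geometric control in the presence of a
black box, \emph{J. Amer. Math. Soc.} 17 (2004), 443--471.

\bibitem{CHO} R. Carles, M. Hayashi and T. Ozawa, Low regularity solutions to
the logarithmic Schr\"odinger equation, \emph{Pure Appl. Anal.} 6 (2024),
859--871.

\bibitem{CH} T. Cazenave and A. Haraux, \'Equations d'\'evolution avec non
lin\'earit\'e logarithmique, \emph{Ann. Fac. Sci. Toulouse Math.} 2 (1980),
21--51.

\bibitem{CFS} I. P. Cornfeld, S. V. Fomin and Ya. G. Sinai,
\emph{Ergodic Theory}, Springer, 1982.

\bibitem{Coron} J.-M. Coron, \emph{Control and Nonlinearity}, American
Mathematical Society, 2007.

\bibitem{DGL} B. Dehman, P. G\'erard and G. Lebeau, Stabilization and control
for the nonlinear Schr\"odinger equation on a compact surface,
\emph{Math. Z.} 254 (2006), 729--749.

\bibitem{Edgar} G. A. Edgar, Complex martingale convergence, in
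\emph{Banach Spaces}, Lecture Notes in Math. 1166, Springer, 1985, 38--59.

\bibitem{Fefferman} C. Fefferman, The multiplier problem for the ball,
\emph{Ann. of Math.} 94 (1971), 330--336.

\bibitem{FCZ} E. Fern\'andez-Cara and E. Zuazua, Null and approximate
controllability for weakly blowing up semilinear heat equations,
\emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 17 (2000), 583--616.

\bibitem{FI} A. V. Fursikov and O. Yu. Imanuvilov, \emph{Controllability of
Evolution Equations}, Lecture Notes Series 34, Seoul National University, 1996.

\bibitem{HK} W. K. Hayman and P. B. Kennedy, \emph{Subharmonic Functions},
Vol.~I, Academic Press, 1976.

\bibitem{Hormander} L. H\"ormander, \emph{The Analysis of Linear Partial
Differential Operators III}, Springer, 1985.

\bibitem{Keich} U. Keich, On $L^p$ bounds for Kakeya maximal functions and the
Minkowski dimension in $\R^2$, \emph{Bull. London Math. Soc.} 31 (1999),
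213--221.

\bibitem{KohnStrang} R. V. Kohn and G. Strang, Optimal design and relaxation of
variational problems II, \emph{Comm. Pure Appl. Math.} 39 (1986), 139--182.

\bibitem{Laurent1d} C. Laurent, Global controllability and stabilization for the
nonlinear Schr\"odinger equation on an interval,
\emph{ESAIM Control Optim. Calc. Var.} 16 (2010), 356--379.

\bibitem{LaurentSurvey} C. Laurent, Internal control of the Schr\"odinger
equation, \emph{Math. Control Relat. Fields} 4 (2014), 161--186.

\bibitem{Lebeau} G. Lebeau, Contr\^ole de l'\'equation de Schr\"odinger,
\emph{J. Math. Pures Appl.} 71 (1992), 267--291.

\bibitem{Loyola} C. Loyola, Unique continuation and stabilization for nonlinear
Schr\"odinger equations under the Geometric Control Condition,
arXiv:2510.14632.

\bibitem{Miller} L. Miller, Controllability cost of conservative systems:
resolvent condition and transmutation, \emph{J. Funct. Anal.} 218 (2005),
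425--444.

\bibitem{Nersesyan} V. Nersesyan, Small-time global exact controllability of
nonlinear Schr\"odinger equations on the circle with bilinear controls,
arXiv:2611.29575.

\bibitem{RosierZhang} L. Rosier and B.-Y. Zhang, Local exact controllability and
stabilizability of the nonlinear Schr\"odinger equation on a bounded interval,
\emph{SIAM J. Control Optim.} 48 (2009), 972--992.

\bibitem{ZhangLi} L. Zhang and X. Li, Global exact controllability for
Schr\"odinger equations with Lipschitz and logarithmic nonlinearities,
arXiv:2610.27658.

\bibitem{Zuazua} E. Zuazua, Remarks on the controllability of the Schr\"odinger
equation, in \emph{Quantum Control: Mathematical and Numerical Challenges},
CRM Proc. Lecture Notes 33, American Mathematical Society, 2003, 193--211.

\end{thebibliography}
\end{document}
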